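\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Cb}{\overline{\mathbb C}_+}
\newcommand{\ind}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\sL}{\mathsf L}\newcommand{\sM}{\mathsf M}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}
\newcommand{\hn}{\hat\nu}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

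\title{Delocalization up to the mobility edge\\ for heavy-tailed random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the phase diagram of symmetric random matrices whose entries have tail index $\alpha\in(0,2)$. There is a single threshold $E_\alpha>0$, which is finite exactly when $\alpha<1$. In $(-E_\alpha,E_\alpha)$ the eigenvectors are completely delocalized, the local law holds on all scales larger than the eigenvalue spacing, and the local statistics are those of the GOE. For stable entries, we also prove that beyond $E_\alpha$ the eigenvectors are carried by a bounded number of coordinates and the local statistics are Poisson. No value of $\alpha$ is excluded. The proof rests on a uniqueness theorem, valid at every real energy, for the fixed point equation satisfied by the law of a diagonal entry of the resolvent.
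\end{abstract}

\section{Introduction}

A disordered quantum system is expected to have extended states at some energies and localized states at others, with a mobility edge in between. On infinite trees, much of this picture is rigorous \cite{Kl,FHS,AW}. Finite matrices are harder, because individual eigenvectors are only visible at the scale of the eigenvalue spacing. Cizeau and Bouchaud \cite{CB} proposed heavy-tailed matrices, or L\'evy matrices, as a model in which the transition can be computed. The predictions were put in their present form by Tarquini, Biroli and Tarzia \cite{TBT}.

Roughly, these predictions are as follows. If the tail index $\alpha$ is at least $1$, the eigenvectors are delocalized and the eigenvalues have GOE statistics at every energy. If $\alpha<1$, this holds up to an explicit energy $E_\alpha$, beyond which the eigenvectors are localized and the statistics are Poisson. Bordenave and Guionnet \cite{BG17} proved a form of delocalization near the origin, for $\alpha$ outside a countable set. In this article we extend their theorem to its optimal range of tail indices, energies and scales, and we prove the above predictions.

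We now give precise statements. Fix $0<\alpha<2$ and set $\beta=\alpha/2$. Let $(X_{ij})_{i\le j}$ be i.i.d.\ symmetric random variables with
\[
\P(|X_{11}|\ge t)\sim t^{-\alpha}\qquad(t\to\infty),
\]
let $X_{ji}=X_{ij}$, and let $A=(n^{-1/\alpha}X_{ij})_{1\le i,j\le n}$. We say that the entries are \emph{stable} if, in addition, $X_{11}$ is $\alpha$-stable, as in \cite{BG17}. Let $(\lambda_i)$ be the eigenvalues of $A$ and $(u_i)$ an orthonormal basis of eigenvectors. For an interval $I$, set $\Lambda_I=\{i:\lambda_i\in I\}$. When $\Lambda_I\ne\emptyset$, the criterion of \cite{BG17} is
\[
Q_I=n\sum_{k=1}^nP_I(k)^2,\qquad P_I(k)=\frac1{|\Lambda_I|}\sum_{i\in\Lambda_I}u_i(k)^2 .
\]
It stays bounded when the eigenvectors in $\Lambda_I$ are evenly spread over the coordinates.

For $z$ in the upper half-plane $\C_+$, let $G(z)=(A-z)^{-1}$. By \cite{BCC}, $G_{11}(z)$ converges in distribution, and the limit law $\nu_z$ solves
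\begin{equation}\label{rde}
R\stackrel d=-\Big(z+\sum_{k\ge1}\xi_kR_k\Big)^{-1}.
\end{equation}
Here $(\xi_k)$ is a Poisson process on $(0,\infty)$ with intensity $\sL(d\xi)=\beta\xi^{-\beta-1}d\xi$, and the $R_k$ are independent copies of $R$, independent of $(\xi_k)$. The limiting spectral measure $\mu_\star$ of \cite{BAG} has Stieltjes transform $m_\star(z)=\int r\,d\nu_z(r)$ and a positive continuous density $f_\star$.

To locate the edge, let $y(z)$, $z\in\Cb$, be the unique nonzero solution of
\begin{equation}\label{yeq}
y=\frac{\Gamma(1-\beta)}{\Gamma(\beta)}\int_0^\infty s^{\beta-1}e^{isz-s^\beta y}\,ds,\qquad|\arg y|\le\pi\beta/2
\end{equation}
(see Lemma \ref{basic}). For real $E$, let $Z_E$ be the real random variable with $\E e^{isZ_E}=e^{isE-s^\beta y(E)}$ for $s\ge0$, and set $a_\pm=\E[|Z_E|^{-\alpha};\pm Z_E>0]$. For $\alpha<1$, let $\lambda_\star(E)$ be the largest eigenvalue of
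\[
\sM(E)=\beta\begin{pmatrix}B_1a_-&B_2(a_++a_-)\\B_2(a_++a_-)&B_1a_+\end{pmatrix},
\qquad B_1=B(\tfrac12-\beta,\tfrac12-\beta),\quad B_2=B(\tfrac12-\beta,\alpha),
\]
where $B$ is the Beta function. This is the function $\lambda(E,\alpha)$ of \cite{TBT,ABL}.

\begin{theorem}[Mobility edge]\label{thedge}
If $\alpha<1$, there is $E_\alpha\in(0,\infty)$ such that $\lambda_\star(E)>1$ for $|E|<E_\alpha$ and $\lambda_\star(E)<1$ for $|E|>E_\alpha$. If $\alpha\ge1$, set $E_\alpha=\infty$. In both cases $z\mapsto\nu_z$ has a weakly continuous extension to $\Cb$. It satisfies $\nu_E(\C_+)=1$ for $|E|<E_\alpha$ and $\nu_E(\R)=1$ for $|E|\ge E_\alpha$.
\end{theorem}

Our main result is the following.

\begin{theorem}[Delocalization below the edge]\label{thdel}
Let $0<\alpha<2$ and let $K\subset(-E_\alpha,E_\alpha)$ be compact.
\begin{enumerate}
\item[(i)] There are $c,C>0$ such that, for every interval $I\subset K$ with $|I|\le1$,
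\[
\P\big(\Lambda_I\ne\emptyset\text{ and }Q_I\le C\big)\ge1-C\exp\big(-c(n|I|)^{\alpha/16}\big).
\]
\item[(ii)] For every $D>0$ there is $C$ such that, with probability at least $1-Cn^{-D}$,
\[
\max_{i:\lambda_i\in K}\|u_i\|_\infty\le C\,\frac{(\log n)^{1/\alpha}}{\sqrt n}.
\]
\item[(iii)] For $E\in K$, $k\ge1$ and $O\in C_c(\R^k)$, the quantity
\[
\E\sum_{i_1,\dots,i_k\text{ distinct}}O\big(nf_\star(E)(\lambda_{i_1}-E),\dots,nf_\star(E)(\lambda_{i_k}-E)\big)
\]
has the same limit as its analogue for the GOE at the centre of the spectrum.
\end{enumerate}
\end{theorem}

\begin{theorem}[Local law]\label{thll}
Let $K\subset\R$ be compact. Assume that $K\subset(-E_\alpha,E_\alpha)$ or that the entries are stable. For every $\eps>0$ there are $c,C>0$ such that, for every interval $I\subset K$,
\[
\P\big(\big||\Lambda_I|/n-\mu_\star(I)\big|>\eps|I|\big)\le Ce^{-cn|I|}.
\]
\end{theorem}

The range of energies in Theorem \ref{thdel} cannot be enlarged.

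\begin{theorem}[Localization beyond the edge]\label{thloc}
Let $0<\alpha<1$ and assume that the entries are stable.
\begin{enumerate}
\item[(i)] Let $K$ be compact and disjoint from $(-E_\alpha,E_\alpha)$. For every $T$ there are $c,C>0$ such that $\P(\Lambda_I\neq\emptyset\text{ and }Q_I\ge T)\ge1-Ce^{-cn|I|}$ for every interval $I\subset K$ with $|I|\le c$.
\item[(ii)] If $|E|>E_\alpha$, then $\sum_i\delta_{n(\lambda_i-E)}$ converges in distribution to a Poisson process of intensity $f_\star(E)$.
\item[(iii)] If $|E|>E_\alpha$ and $L>0$, then
\[
\lim_{\eps\to0}\limsup_{n\to\infty}\ \E\sum_{i:|\lambda_i-E|\le L/n}\ \sum_{k=1}^nu_i(k)^2\,\ind\{u_i(k)^2\le\eps\}=0 .
\]
\end{enumerate}
\end{theorem}

Statement (iii) says that the eigenvectors near $E$ have almost all of their mass on at most $1/\eps$ coordinates.

Let us compare with earlier work. Theorem 1.2 of \cite{BG17} gives $Q_I\le C$ when $\alpha$ avoids a countable set, $I$ lies in a small neighbourhood of $0$, and $|I|\ge n^{-\rho}(\log n)^C$ with $\rho=\min(\alpha/(4+\alpha),1/4)$. Theorem \ref{thdel}(i) holds for every $\alpha$, up to the edge, and as soon as $n|I|\to\infty$. Theorem \ref{thll} for stable entries is conjectured in \cite{BG17}. The divergence of $Q_I$ was known at large energy for $\alpha<2/3$ \cite{BG13,BG17}.

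Aggarwal, Lopatto and Yau \cite{ALY} proved $\|u_i\|_\infty\le n^{-1/2+\eps}$ and GOE statistics in two regions. One is $1<\alpha<2$ and $E\ne0$. The other is $|E|$ small, with $\alpha$ outside the countable set of \cite{BG17}. For $\alpha<1$, Aggarwal, Bordenave and Lopatto \cite{ABL} studied $\nu_{E+i\eta}$ as $\eta\to0$. They showed that the imaginary part survives where $\lambda_\star>1$ and vanishes on the unbounded components of $\{\lambda_\star<1\}$. They also showed that $\lambda_\star=1$ has a unique positive solution when $\alpha$ is close to $0$ or to $1$. Their analysis takes $n\to\infty$ before $\eta\to0$, so it does not reach individual eigenvectors. To our knowledge, Poisson statistics at a finite energy were not known for any $\alpha$.

Some questions remain. We do not identify the local statistics at $\pm E_\alpha$. We do not prove that the power of the logarithm in Theorem \ref{thdel}(ii) is optimal. Theorem \ref{thloc} requires stable entries, and our compactness arguments give no rate for $\eps$ in Theorem \ref{thll}.

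Section \ref{secout} outlines the proof. Section \ref{secfp} studies the fixed point equation and proves Theorem \ref{thedge}. Section \ref{secll} proves the local law and its consequences. Sections \ref{secgoe} and \ref{secpoi} treat the local statistics in the two phases. An event holds \emph{with overwhelming probability} if its complement has probability $O(n^{-D})$ for every $D$.

\section{Outline of proof}\label{secout}

\subsection{Connection with the resolvent}

We write $z=E+i\eta$. Let $G^{(k)}$ be the resolvent of $A$ with row and column $k$ removed, padded with zeros, and let $x$ be the $k$-th row of $A$. The Schur and Ward identities read
\begin{equation}\label{schur}
G_{kk}=-\frac1w,\quad w=z-A_{kk}+x^TG^{(k)}x,\qquad G_{jl}-G^{(k)}_{jl}=\frac{G_{jk}G_{kl}}{G_{kk}},\qquad\sum_l|G_{kl}|^2=\frac{\Im G_{kk}}\eta .
\end{equation}
They imply
\begin{equation}\label{rank}
\sum_j|G_{jj}-G^{(k)}_{jj}|\le1/\eta .
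\end{equation}
For $z'=E+i\eta'$ with $0<\eta'\le\eta$, the spectral theorem gives
\begin{equation}\label{mono}
\frac{\eta'}\eta\Im G(z)\le\Im G(z')\le\frac\eta{\eta'}\Im G(z),\qquad|G_{kk}(z')-G_{kk}(z)|\le\Big(\frac\eta{\eta'}-1\Big)\Im G_{kk}(z).
\end{equation}
For $I=[E-\eta,E+\eta]$ it also gives, as in \cite[Lemma 3.1]{BG17},
\begin{equation}\label{PI}
\sum_{i\in\Lambda_I}u_i(k)^2\le2\eta\Im G_{kk}(z).
\end{equation}
Finally, set $p_\zeta(t)=\Im(t-\zeta)^{-1}$ for $\zeta\in\C_+$. Let $\mathcal W$ be the space of functions $g$ such that $(1+t^2)g(t)$ is continuous on $\R\cup\{\infty\}$, with norm $\sup(1+t^2)|g(t)|$. By uniqueness in the Herglotz representation, the span of the $p_\zeta$ is dense in $\mathcal W$.

\subsection{The fixed point equation}

Let $\mu$ be a probability measure on $\Cb$ with $\int|r|^\beta d\mu<\infty$. Put $\Sigma_\mu=\sum_k\xi_kR_k$, where the $R_k$ are i.i.d.\ with law $\mu$. For $z\in\Cb$ and $(z,\mu)\ne(0,\delta_0)$, let $\Phi_z(\mu)$ be the law of $-(z+\Sigma_\mu)^{-1}$. A fixed point of $\Phi_z$ is carried either by $\R$ or by $\C_+$, and we call it \emph{real} or \emph{non-real} accordingly. In \cite{BG17}, the fixed point is controlled near $z=0$ by inverting a linearized operator, which is the source of the exceptional set. We use a global statement instead.

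\begin{proposition}\label{puniq}
For every $z\in\Cb$, the map $\Phi_z$ has at most one non-real fixed point.
\end{proposition}

The proof combines the contraction of the hyperbolic metric, used on trees by Froese, Hasler and Spitzer \cite{FHS}, with a mass transport identity in the spirit of \cite{AL}. The next two propositions decide when the non-real fixed point exists.

\begin{proposition}\label{pcrit}
Let $E\in\R$.
(a) If $\alpha<1$ and $\Phi_E$ has a non-real fixed point, then $\lambda_\star(E)>1$.
(b) If $\nu_{E+i\eta}$ converges to a real fixed point as $\eta\to0$, then $\alpha<1$ and $\lambda_\star(E)\le1$.
\end{proposition}

For $\alpha<1$, part (b) is essentially the delocalization theorem of \cite{ABL}. We give a short proof that also covers $\alpha\ge1$.

\begin{proposition}\label{pcross}
If $\alpha<1$, then $\lambda_\star-1$ is even, positive at $0$, and has exactly one zero in $(0,\infty)$, after which it is negative.
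\end{proposition}

To pass to finite $n$, we consider the empirical measure $\hn_z=\frac1n\sum_k\delta_{G_{kk}(z)}$. By \eqref{rank}, changing one row moves it by $O(1/(n\eta))$. We deduce that $\hn_z$ is close to some fixed point of $\Phi_z$, except with probability $Ce^{-cn\eta}$. Below the edge there are at most two fixed points, and they are separated. Since $\hn_z$ is continuous in $\eta$, it cannot jump from the non-real one to the real one. No quantitative stability estimate is needed.

\section{Analysis of the limiting fixed point equation}\label{secfp}

\subsection{Preliminaries}

For i.i.d.\ marks $v_k$ with $\Re v_k\ge0$, the L\'evy--Khintchine formula is
\begin{equation}\label{LK}
\E e^{-\sum\xi_kv_k}=\exp\big(-\Gamma(1-\beta)\E v_1^\beta\big).
\end{equation}
Thus $\E e^{is\Sigma_\mu}=e^{-s^\beta y_\mu}$ for $s\ge0$, where $y_\mu=\Gamma(1-\beta)\int(-ir)^\beta d\mu$. For $w\in\C_+$ and $0<q\le1$,
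\begin{equation}\label{negmom}
(-iw)^{-q}=\frac1{\Gamma(q)}\int_0^\infty s^{q-1}e^{isw}ds,\qquad\Re(-iw)^{-q}\ge\cos(\pi q/2)|w|^{-q}.
\end{equation}
Apply this to $w=z+i\eps+\Sigma_\mu$ and let $\eps\to0$. For $q<1$ we get
\begin{equation}\label{apriori}
\E|z+\Sigma_\mu|^{-q}\le C_q\Big(\int|r|^\beta d\mu\Big)^{-q/\beta}.
\end{equation}
In particular $\Phi_z(\mu)$ is well defined. By \eqref{LK}, it is continuous in $(z,\mu)$ along weakly convergent sequences with a bounded moment of some order larger than $\beta$.

\begin{lemma}\label{basic}
(i) The pairs $(z,\mu)$ with $|z|\le T$ and $\Phi_z(\mu)=\mu$ form a compact set, on which $\int|r|^qd\mu$ is bounded for each $q<1$.

(ii) Equation \eqref{yeq} has a unique nonzero solution $y(z)$. It is continuous on $\Cb$ and satisfies $|\arg y(z)|<\pi\beta/2$. Every fixed point $\mu$ of $\Phi_z$ has $y_\mu=y(z)$.

(iii) Every fixed point is real or non-real. There is at most one real fixed point, and none if $\Im z>0$.
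\end{lemma}

\begin{proof}
(i) For fixed points, $\int|r|^\beta d\mu$ is bounded below. Otherwise $\Sigma_\mu\to0$ in probability along a sequence, and then $|R|\ge1/(T+1)$ with probability tending to one, a contradiction. Now \eqref{apriori} bounds the moments, and compactness follows from the continuity of $\Phi$.

(ii) Let $\varphi_z(y)$ be the right side of \eqref{yeq}. By \eqref{negmom}, $\varphi_z(y_\mu)=y_{\Phi_z(\mu)}$. So $y_\mu$ is a solution for every fixed point $\mu$. Fixed points exist for $z\in\C_+$, hence for real $z$ by (i).

Any $y\neq0$ in the closed cone $|\arg y|\le\pi\beta/2$ equals $y_\mu$ for some $\mu$ on $\R$. The boundary of the cone corresponds to $\mu$ carried by a half-line. If $\mu$ is carried by $[0,\infty)$, then $\Sigma_\mu$ is unbounded above, so $\Phi_z(\mu)$ is not carried by $[0,\infty)$. The other half-line is symmetric, so no solution lies on the boundary. If $y$ is interior, $\Sigma_\mu$ has full support in $\R$ and $\varphi_z(y)$ is interior. Thus $\varphi_z$ is a holomorphic self-map of the open cone. It is not the identity, since it vanishes at infinity. By Schwarz's lemma it has at most one fixed point. Continuity follows from (i).

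(iii) By \eqref{LK}, $\Im\Sigma_\mu$ is either zero or a positive stable variable. If $\mu$ is real, $y_\mu$ determines the law of $\Sigma_\mu$, hence $\Phi_z(\mu)$.
\end{proof}

By \eqref{negmom}, $m_\star(z)=i\int_0^\infty e^{isz-s^\beta y(z)}ds$. This extends continuously to $\Cb$, and $f_\star(E)=\Im m_\star(E)/\pi$ is the density of $Z_E$ at $0$. Since $Z_E-E$ is $\beta$-stable with jumps of both signs, its density is continuous and positive. So $f_\star>0$. Moreover $a_\pm\in(0,\infty)$ if $\alpha<1$, while $a_\pm=\infty$ if $\alpha\ge1$.

We shall use Mecke's formula. It says that the expected sum of a nonnegative functional over the marked points $(\xi_k,R_k)$ is obtained by adding one independent point to the process and integrating it against $\sL\otimes\mu$.

\subsection{Uniqueness: proof of Proposition \ref{puniq}}

Let $\mu,\mu'$ be non-real fixed points. Given a coupling of them, let $(R_k,R'_k)_{k\ge1}$ be i.i.d.\ with this law, and set
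\[
w=z+\sum_k\xi_kR_k,\quad w'=z+\sum_k\xi_kR_k',\quad b=\Im w,\quad b'=\Im w',\quad(R_0,R_0')=(-1/w,-1/w').
\]
By \eqref{LK}, the law of $(R_0,R_0')$ is a continuous function from the compact convex set of couplings to itself. By the Schauder--Tychonoff theorem we may assume that $(R_0,R'_0)$ has the same law as $(R_1,R'_1)$. Since $b$ dominates a positive stable variable, $1/b$ has finite moments of all orders, and so does $|R_0|\le1/b$. The same holds with primes.

\paragraph{Step 1: integrability.} Set
\[
q_k=\frac{|R_k-R'_k|}{\sqrt{\Im R_k\Im R_k'}},\qquad S=\frac1{\sqrt{bb'}}\sum_{k\ge1}\xi_k|R_k-R_k'| .
\]
Then $q_0=|w-w'|/\sqrt{bb'}\le S$. Choose $\xi_*$ with $\sL(\xi_*,\infty)=1/2$, and let $Y$ be the contribution to $S$ of the points $\xi_k\le\xi_*$. The Cauchy--Schwarz inequality gives $\E Y<\infty$. It also gives $\sum_k\xi_k\sqrt{\Im R_k\Im R_k'}\le\sqrt{bb'}$, whence
\[
q_0\le S\le Y+\max_{k:\xi_k>\xi_*}q_k .
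\]
Therefore $\E(q_0\wedge N)\le\E Y+\frac12\E(q_0\wedge N)$ for every $N$. It follows that $\E q_0<\infty$, and then that $\E S<\infty$.

\paragraph{Step 2: mass transport.} We compute in two ways
\[
\Theta=\int\sL(d\xi)\,\E\frac{\xi\,|R_1-R_1'|\sqrt{\Im R_2\Im R_2'}}{|1-\xi R_1R_2|\,|1-\xi R_1'R_2'|}.
\]
First replace $(R_2,R_2')$ by $(-1/w,-1/w')$, taken independent of $(R_1,R_1')$. The integrand becomes $\xi|R_1-R_1'|\sqrt{bb'}/(|w+\xi R_1||w'+\xi R_1'|)$. Mecke's formula gives
\begin{equation}\label{mt1}
\Theta=\E\frac1{|ww'|}\sum_k\xi_k|R_k-R_k'|\sqrt{(b-\xi_k\Im R_k)(b'-\xi_k\Im R_k')}\le\E S<\infty .
\end{equation}
Next replace $(R_1,R_1')$ instead. The integrand becomes $\xi|w-w'|\sqrt{\Im R_2\Im R_2'}/(|w+\xi R_2||w'+\xi R_2'|)$, so
\begin{equation}\label{mt2}
\Theta=\E\frac1{|ww'|}\sum_j\xi_j\sqrt{\Im R_j\Im R_j'}\ \Big|\sum_{k\ne j}\xi_k(R_k-R_k')\Big| .
\end{equation}
Apply the triangle inequality in \eqref{mt2}, exchange the sums, and apply the Cauchy--Schwarz inequality to the sum over $j\ne k$. The result is exactly \eqref{mt1}. Since $\Theta$ is finite, the triangle inequality is almost surely an equality for every $j$.

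\paragraph{Step 3: the equality case.} Suppose that $\P(R_1\ne R_1')>0$. By Step 2, all the nonzero differences $R_k-R_k'$, $k\ge1$, have the same argument. As they are i.i.d., this argument $\theta$ is deterministic. Then $w-w'$ is almost surely nonzero with argument $\theta$. By stationarity, $R_0-R_0'=(w-w')/(ww')$ has argument $\theta$ too. Hence $ww'>0$, which is impossible for $w,w'\in\C_+$. So $\mu=\mu'$.\qed

\subsection{The criterion: proof of Proposition \ref{pcrit}}

We write $Z=Z_E$.

\paragraph{Proof of (a).} Choose $\tau\in\R$ such that $(1,e^{\pi\tau})$ is the Perron eigenvector of $\sM(E)$. On $\Cb\setminus\{0\}$ define
\begin{equation}\label{defF}
F(r)=|r|^{\beta-1/2}e^{\tau\arg r},\qquad\check F(w)=\frac{F(-1/w)}{|w|},\qquad T(r)=\int\sL(d\xi)\sqrt\xi\ \E\check F(Z+\xi r).
\end{equation}
By scaling, $T(r)=\sum_\pm a_\pm\int\sL(d\xi)\sqrt\xi\,\check F(\pm1+\xi r)$. This function is homogeneous of degree $\beta-1/2$. It is continuous, because $|\pm1+\xi e^{i\theta}|\ge|1-\xi|$ and $\beta+1/2<1$. Evaluating the Beta integrals gives
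\[
T(\pm1)=\beta B_1a_\mp F(\pm1)+\beta B_2(a_++a_-)F(\mp1)=\lambda_\star F(\pm1).
\]
Now $\check F$ is the modulus of a holomorphic function, so $\log T$ is subharmonic in $\C_+$. By homogeneity, $\theta\mapsto\log T(e^{i\theta})$ is convex. As $\log F(e^{i\theta})$ is linear, we obtain
\begin{equation}\label{TF}
T\le\lambda_\star F\quad\text{on }\Cb\setminus\{0\}.
\end{equation}

Let $\mu$ be a non-real fixed point, let $R\sim\mu$, and let $w=E+\Sigma_\mu$. If $\mathcal C$ is an independent standard Cauchy variable, $\Re w+\mathcal C\Im w$ has characteristic function $\E e^{isw}$ for $s\ge0$. So it has the law of $Z$. For $r\in\C_+$, the function $\check F(\cdot+\xi r)$ is bounded and subharmonic, hence at most its Poisson integral. Thus $\E\check F(w+\xi r)\le\E\check F(Z+\xi r)$. With \eqref{TF} and Mecke's formula,
\[
\lambda_\star\E\big[\sqrt{\Im R}\,F(R)\big]\ge\E\Big[\sum_k\sqrt{\xi_k\Im R_k}\ \check F(w)\Big]>\E\big[\sqrt{\Im w}\,\check F(w)\big]=\E\big[\sqrt{\Im R}\,F(R)\big].
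\]
The last quantity is positive and at most $C\E|R|^\beta<\infty$. Hence $\lambda_\star>1$.

\paragraph{Proof of (b).} We assume that $\alpha\ge1$ or $\lambda_\star(E)>1$, and derive a contradiction. For $r\in\C_+$ put $c(r)=\Re r/\Im r$. To a nonnegative $h\in C_c(\R)$ associate $\phi(r)=(\Im r)^\beta h(c(r))$. The substitution $u=Z/\xi$ gives
\[
\mathcal Lh(c):=\int\sL(d\xi)\,\E\,\phi\Big(\frac{-1}{Z+\xi(c+i)}\Big)=\beta\int_\R k(-c-c')\,\omega(c')^2h(c')\,dc',
\]
where $k(u)=a_{\sgn u}|u|^{\alpha-1}$ and $\omega(c)=(1+c^2)^{-\beta/2}$.

We claim that $h$ can be chosen so that $\mathcal Lh>h$ everywhere. If $\alpha\ge1$, then $k=\infty$ and any $h\ne0$ works. If $\alpha<1$, consider the symmetric kernel $\beta\omega(c)k(-c-c')\omega(c')$ on $L^2(\R)$. For large $|c|,|c'|$ it is equivalent to $\beta k(-c-c')|cc'|^{-\beta}$, which is homogeneous of degree $-1$. Integrating the latter kernel at $c=\pm1$ against $|c'|^{-1/2}$, over each half-line, gives the entries of $\sM(E)$. So the functions $F(\sgn c)|c|^{-1/2}\ind\{N\le|c|\le N^2\}$ have Rayleigh quotients tending to $\lambda_\star>1$ as $N\to\infty$. By monotone convergence, the kernel
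\[
\beta\,\chi(c)\omega(c)\,\big(k(-c-c')\wedge N'\big)\,\omega(c')\chi(c')
\]
has norm larger than $1$ for some $N'$ and some $\chi\in C_c(\R)$ with $0\le\chi\le1$. It is continuous, nonnegative and compactly supported. Its norm is therefore an eigenvalue, with a nonnegative eigenfunction $f\in C_c(\R)$. Set $h=f/\omega$. Then $\mathcal Lh>h$ where $h>0$, and $\mathcal Lh>0$ everywhere. This proves the claim.

Let $z=E+i\eta$, $R\sim\nu_z$ and $w=z+\Sigma_{\nu_z}$. At most one point satisfies $\xi_k\Im R_k>\frac12\Im w$. Mecke's formula and the scaling of $\sL$ give
\[
\E\phi(R)\ge\E\big[(\Im R)^\beta\Psi_\eta(c(R))\big],\qquad\Psi_\eta(c)=\int\sL(d\xi)\,\E\Big[\phi\Big(\frac{-1}{w+\xi(c+i)}\Big);\ \xi>\Im w\Big].
\]
By assumption, $w\to Z$ in distribution as $\eta\to0$. By Fatou's lemma, $\liminf\Psi_\eta(c_\eta)\ge\mathcal Lh(c)$ whenever $c_\eta\to c$. So for small $\eta$ we have $\Psi_\eta>h$ on the compact set $[-1,1]\cup\operatorname{supp}h$. As $\E\phi(R)<\infty$, this forces $\P(|c(R)|\le1)=0$.

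On the other hand, the real fixed point charges both half-lines, by Lemma \ref{basic}(ii). For small $\eta$, $\Re R$ therefore takes both signs, and $\Re w$ has full support. So $\P(|c(R)|\le1)\ge\P(|\Re w|\le\eta)>0$, a contradiction.\qed

\subsection{A single edge: proof of Proposition \ref{pcross}}

Since $y(-E)=\overline{y(E)}$, the function $\lambda_\star$ is even. In this subsection we set
\[
t=\sin\pi\beta,\qquad\kappa=\cos\pi\beta,\qquad\rho=\frac{\Gamma(1-\beta)\Gamma(\frac12+\beta)^2}{\pi\Gamma(1+\beta)}.
\]
The function $\log\rho$ is convex in $\beta\in[0,\frac12]$, because $(\log\Gamma)''$ is positive and decreasing. The values of $\rho$ at $\beta=0,\frac14,\frac12$ are $1$, $0.646\ldots$ and $2/\pi$. Hence $\rho\le(2/3)^{4\beta}\le e^{-t/2}$ for $\beta\le\frac14$, and $\rho\le2/3$ for $\beta\ge\frac14$. In all cases
\begin{equation}\label{rho}
\rho\le2/(2+t).
\end{equation}

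\paragraph{Step 1: reduction to a circle.} Define
\[
J=\frac{\Gamma(1-\beta)\Gamma(\alpha)}{\Gamma(\beta)}\big(a_+e^{i\pi\beta}+a_-e^{-i\pi\beta}\big)=\frac{\Gamma(1-\beta)}{\Gamma(\beta)}\int_0^\infty s^{\alpha-1}e^{isE-s^\beta y(E)}ds .
\]
The equality comes from \eqref{negmom}. Note that $|\arg J|\le\pi\beta$. The reflection formula gives $B_1=2tB_2$ and $\kappa\beta B_2(a_+e^{i\pi\beta}+a_-e^{-i\pi\beta})=J/\rho$. It follows that $\det\sM<0$ and $\kappa^2\det(1-\sM)=1-|t+J/\rho|^2$. So $\lambda_\star-1$ has the sign of $|J+t\rho|-\rho$.

Let $g(x)=\int_0^\infty e^{-vx-v^{1/\beta}}dv$. For $E>0$ let $x=(-iE)^{-\beta}y(E)$, so that $0<\arg x<\pi\beta$. The substitution $v=(-izs)^\beta$ for $z\in i(0,\infty)$, followed by analytic continuation in $z$, turns \eqref{yeq} and the definition of $J$ into
\[
(-iE)^\alpha x=C_\beta\,g(x),\qquad J=-xg'(x)/g(x),
\]
with $C_\beta>0$. As $E\to\infty$ we have $x\to0$ and $J\to0$, so $\lambda_\star<1$ for large $E$. At $E=0$ a direct computation gives $J=1$, so $\lambda_\star(0)>1$. Since $1+J\ne0$, the implicit function theorem applies and gives
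\[
E\frac{dJ}{dE}=-\alpha\Big(J-\frac{J'}{1+J}\Big),\qquad\text{where }J':=\frac{x^2g''(x)}{g(x)} .
\]
It suffices to show that $|J+t\rho|$ has negative derivative whenever it equals $\rho$. At such a point, write $J=re^{i\varphi}$. Then $r^2+2t\rho r\cos\varphi=\rho^2\kappa^2$ and $\cos\varphi\ge\kappa$. Therefore
\[
r\le\frac{\rho\kappa}{t+\sqrt{1+t^2}},\qquad\Re\frac J{J+t\rho}=\frac{r(r+t\rho\cos\varphi)}{\rho^2}\ge\frac{r\kappa\sqrt{1+t^2}}\rho,\qquad|1+J|\ge1+\kappa r .
\]
So it is enough to prove that
\begin{equation}\label{goal}
|J'|/r^2<\sqrt{1+t^2}\,(\kappa/r+\kappa^2).
\end{equation}

\paragraph{Step 2: comparison with real arguments.} For $u>0$ and $k\ge0$, let $g_k(u)=|g^{(k)}(u)|$ and $j_k(u)=ug_{k+1}(u)/g_k(u)$. Then $j_k(u)$ is the mean of the density proportional to $v^ke^{-v-(v/u)^{1/\beta}}$. It is thus increasing in $u$ and less than $k+1$. Integrating $j_k(u)/u$ gives $g_k(\kappa u)\le\kappa^{-j_k(u)}g_k(u)$.

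A log-concave density on $(0,\infty)$ has a submultiplicative survival function, so its second moment is at most twice its squared mean. Hence $g_0g_2\le2g_1^2$, that is, $j_1\le2j_0$.

We also use a theorem of Bondesson \cite{Bo}: a power of a Gamma variable with exponent at least $1$ is a generalized gamma convolution. This means that its Laplace transform is of the form $\exp(-a\zeta-\int\log(1+\zeta/s)\,U(ds))$ with $a\ge0$ and $U\ge0$. On $\C\setminus(-\infty,0]$, the modulus of such a function at $\zeta$ is at least its value at $|\zeta|$. We apply this to the density proportional to $s^{\alpha-1}e^{-s^\beta}$, whose Laplace transform at $\zeta=x^{-1/\beta}$ is a constant times $x^2g'(x)$. It yields $|g'(x)|\ge g_1(|x|)$.

Finally $|g^{(k)}(x)|\le g_k(\kappa|x|)$, because $\Re x\ge\kappa|x|$. With $j=j_0(|x|)<1$, these facts give
\begin{equation}\label{jb}
\frac{|J'|}{r^2}=\frac{|g(x)g''(x)|}{|g'(x)|^2}\le\frac{2g_1(\kappa|x|)^2}{g_1(|x|)^2}\le2\kappa^{-4j},\qquad r\ge\frac{|x|g_1(|x|)}{g_0(\kappa|x|)}\ge j\kappa^j .
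\end{equation}

\paragraph{Step 3: an elementary inequality.} Let $P=2+3t+\frac53t^2$. From \eqref{rho} and $\sqrt{1+t^2}\ge1+t^2/3$ we get $r\le2\kappa/P<\kappa$. So the right side of \eqref{goal} is at least
\[
\sqrt{1+t^2}\,(P/2+1-t^2)\ge2\sqrt{1+t^2}\,(1+2t/3)\ge2e^{t/2+t^2/3}.
\]
Put $L=\log(1/\kappa)$ and $\ell=jL\le L$. Since $\kappa L\le(1-\kappa^2)/2$, \eqref{jb} gives $\ell e^{-\ell}\le rL\le t^2/P\le3/20$. We cannot have $\ell\ge1$, for then $\kappa L=Le^{-L}\le\ell e^{-\ell}\le rL$. Hence $\ell<0.18$, so $e^\ell<6/5$ and $4\ell\le24t^2/(5P)$. This is less than $t/2+t^2/3$, because
\[
P\Big(\frac12+\frac t3\Big)-\frac{24}5t\ge1-\frac{79}{30}t+\frac{11}6t^2>0 .
\]
Thus $2\kappa^{-4j}=2e^{4\ell}<2e^{t/2+t^2/3}$, and \eqref{goal} follows.\qed

\subsection{Proof of Theorem \ref{thedge}}

By Lemma \ref{basic} and Proposition \ref{puniq}, $\nu_z$ is the only fixed point for $z\in\C_+$, and it is continuous in $z$. For real $E$, the set of limit points of $\nu_z$ as $z\to E$ is a decreasing intersection of compact connected sets. So it is nonempty and connected. It consists of fixed points of $\Phi_E$, of which there are at most two. Hence it is a single point $\nu_E$, and the extension is continuous. Propositions \ref{pcrit} and \ref{pcross} give the remaining statements. They also show that $\nu_E$ is the only fixed point when $|E|\ge E_\alpha$.\qed

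\section{Local law: proofs of Theorems \ref{thll}, \ref{thdel}(i)--(ii) and \ref{thloc}(i)}\label{secll}

Fix $p=(3+\beta)/4$. In view of Section \ref{secgoe}, we allow here any sequence of real symmetric matrices whose entries on and above the diagonal are independent and symmetric, and satisfy
\begin{equation}\tag{H}\label{H}
\sup_{x\ge n^{-1/2}}\big|nx^\alpha\P(|A_{ij}|>x)-1\big|\to0,\quad n\E\big[|A_{ij}|^{2p};|A_{ij}|\le n^{-1/2}\big]\to0,\quad A_{ii}\stackrel\P\to0,
\end{equation}
uniformly in $i\ne j$. L\'evy matrices satisfy \eqref{H}. Let $K$ be compact and $\cS=K+i[0,1]$. We treat two cases together.

\medskip\noindent\emph{Case I.} We assume $K\subset(-E_\alpha,E_\alpha)$ and set $\cF=\{(z,\nu_z):z\in\cS\}$.

\noindent\emph{Case II.} We assume that $A$ is a L\'evy matrix with stable entries and set $\cF=\{(z,\mu):z\in\cS,\ \Phi_z(\mu)=\mu\}$.

\medskip\noindent
In both cases $\cF$ is compact. We can therefore find $a>0$ and a Lipschitz function $0\le\psi\le1$ such that $\mu(\psi)\ge1/2$ for all $(z,\mu)\in\cF$. We take $\psi$ supported in $\{\Im r\ge a,\ |r|\le1/a\}$ in Case I, and in $\{a\le|r|\le1/a\}$ in Case II. By Proposition \ref{puniq},
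\begin{equation}\label{gap}
z\in\cS,\quad\Phi_z(\mu)=\mu,\quad\mu(\psi)>0\quad\Longrightarrow\quad(z,\mu)\in\cF .
\end{equation}
Let $d$ be the bounded Lipschitz distance, and give pairs $(z,\mu)$ the distance $|z-z'|+d(\mu,\mu')$. Set
\[
\Upsilon(r)=\Im r+(1+|r|)^p,\qquad\gamma_z=\inf_{\eta\le\eta'\le1}\hn_{E+i\eta'}(\psi).
\]

\begin{proposition}\label{pll}
There is $M$ with the following property. For every $\eps>0$ there are $c,C>0$ such that, for all $z\in\cS$ with $\eta>0$, with probability at least $1-Ce^{-cn\eta}$,
\[
\hn_z(\Upsilon)\le M,\qquad\gamma_z\ge\tfrac14,\qquad\dist((z,\hn_z),\cF)\le\eps,\qquad\big|\tfrac1n\Im\Tr G(z)-\Im m_\star(z)\big|\le\eps .
\]
\end{proposition}

In the proof we may assume that $n\eta$, and hence $n$, is larger than any given constant.

\subsection{Integration over one row}

We write $\E_k,\P_k$ for integration over the $k$-th row $x$, the other entries being fixed. Let $H=G^{(k)}$, and let $\hn^{(k)}_z$, $\gamma_z^{(k)}$ be defined with $H$ in place of $G$. The variable $w$ is as in \eqref{schur}. The three lemmas below also hold when $H$ is the padded resolvent of a smaller minor.

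\begin{lemma}\label{lweak}
Consider deterministic minors and points $z_n\to z$ with $n\Im z_n\to\infty$. If $\hn^{(k)}_{z_n}\to\mu$ weakly and $\hn^{(k)}_{z_n}(\Upsilon)$ is bounded, then $w\to z+\Sigma_\mu$ in distribution.
\end{lemma}

\begin{proof}
For $\delta>0$, the points $(x_j^2,H_{jj})$ with $|x_j|>\delta$ converge to a Poisson process with intensity $\sL\otimes\mu$ restricted to $\xi>\delta^2$. By subadditivity and \eqref{H},
\[
\E_k\Big|\sum_jx_j^2H_{jj}\ind\{|x_j|\le\delta\}\Big|^p\le C\delta^{2p-\alpha}+o(1).
\]
So $\sum_jx_j^2H_{jj}\to\Sigma_\mu$. For the off-diagonal terms, truncate the $x_j$ at a level $T$. This changes nothing outside an event of probability $O(T^{-\alpha})$. By symmetry and the Ward identity, the truncated sum has second moment at most $C_Tn^{-2}\sum_{j,l}|H_{jl}|^2=O(1/(n\Im z_n))$.
\end{proof}

The Gaussian linearization in the next proof is borrowed from \cite{BG13}.

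\begin{lemma}\label{lim}
In Case I, assume that $\gamma_z^{(k)}\ge1/8$. Then, for $1\le s\le\sqrt n$ and $T\ge1$,
\begin{equation}\label{lap}
\E_ke^{-s\,x^T(\Im H)x}\le e^{-cs^\beta}+e^{-cn\eta},\qquad\P_k(|G_{kk}|\ge T)\le Ce^{-cT^{\beta/2}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be a centred Gaussian vector with covariance $\Im H$, and let $\varphi_j$ be the characteristic function of $x_j$. The first expectation equals $\E\prod_j\varphi_j(\sqrt{2s}\,W_j)$.

Take a $2$-Lipschitz function $\vartheta$ with $\ind_{[1,2]}\le\vartheta\le\ind_{[1/2,3]}$. At least $n/8$ of the $W_j$ have variance in $[a,1/a]$, so $\frac1n\sum_j\vartheta(W_j)$ has mean at least some $2c_1>0$. As a function of the underlying standard Gaussian vector it is $2(n\eta)^{-1/2}$-Lipschitz, because $\|\Im H\|\le1/\eta$. By Gaussian concentration, at least $c_1n$ of the $W_j$ lie in $[1/2,3]$, except with probability $e^{-cn\eta}$. For $1/2\le u\le\sqrt n$, \eqref{H} gives $\varphi_j(u)\ge0$ and
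\[
1-\varphi_j(u)\ge(1-\cos1)\,\P(1<u|x_j|\le2)\ge cu^\alpha/n .
\]
The first bound follows.

For the second, we may assume $T\le1/\eta$. Put $\eta'=\eta\sqrt T\le1$. If $|G_{kk}|\ge T$, then $x^T(\Im H)x\le1/T$. By \eqref{mono}, this implies $x^T\Im H(E+i\eta')x\le T^{-1/2}$. Now use Markov's inequality and the first bound at $E+i\eta'$, with $s=\sqrt T$.
\end{proof}

Call $H$ \emph{$a$-regular} if there is a set $\cJ$ of at least $n/10$ indices such that $|H_{jj}|\ge a$ on $\cJ$, and $|H_{jl}|\le a/5$ for all but $10^{-5}n^2$ pairs $j\ne l$ in $\cJ$. In Case II, suppose that $\hn_z^{(k)}(\psi)\ge1/8$, and take $\cJ=\{j:a\le|H_{jj}|\le1/a\}$. The Ward identity gives
\begin{equation}\label{pairs}
\#\{(j,l)\in\cJ^2:|H_{jl}|>a/20\}\le Cn/\eta .
\end{equation}
So $H$ is $a$-regular when $n\eta$ is large.

\begin{lemma}\label{lfour}
Assume that the entries are stable, that $H$ is $a$-regular and that $\eta\ge c/n$. Then $|\E_ke^{isw}|\le C(1+s)^{-2}$ for $s\ge0$. Consequently $\E_k\Im G_{kk}\le C$ and $\E_k|G_{kk}|^q\le C_q$ for $q<1$. The same bounds hold when any one coordinate $x_j$ is frozen at an arbitrary value.
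\end{lemma}

\begin{proof}
Since $|e^{isw}|\le e^{-s\eta}$, we may assume $2\le s\le e^{\sqrt n/4}$. Put $m=\lceil3\log s\rceil$. Write $x_j=\sqrt{S_j}\,g_j$, where the $S_j$ are positive $\beta$-stable, the $g_j$ are standard Gaussian, and all are independent. Remove the frozen coordinate, if any, from $\cJ$. Order $\cJ$ by decreasing $S_j$ and cut the first $5m$ indices into $m$ blocks of five.

By a binomial estimate, all these indices have $S_j\ge cm^{-1/\beta}$, except with probability $e^{-m}$. The order is uniformly random. Given the previous blocks, a block therefore has all its off-diagonal entries $|H_{jl}|\le a/5$ with probability at least $1/2$. So, except with probability $e^{-m}+2^{-m}$, there is a block for which the $5\times5$ matrix $N=(\sqrt{S_jS_l}H_{jl})$ has least singular value $\sigma\ge cm^{-1/\beta}$.

Integrate over the five Gaussian variables $g$ of this block. We have $-isw=g^TUg+2u^Tg+u_0$ with $U=-isN$. The complex symmetric matrix $\big(\begin{smallmatrix}U&u\\u^T&u_0\end{smallmatrix}\big)$ has nonnegative real part, since $\Im H\ge0$. The integral equals
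\[
\det(1+2U)^{-1/2}\exp\big(-u_0+u^T(U+\tfrac12)^{-1}u\big).
\]
A Schur complement of a matrix with nonnegative real part has nonnegative real part, so the exponential has modulus at most $1$. The integral is thus at most $(s\sigma)^{-5/2}$ in modulus; this is trivial if $s\sigma\le1$. This proves the first bound. The others follow from \eqref{negmom}.
\end{proof}

\begin{corollary}\label{crow}
In both cases, there is $M_0$ such that $\E_k\Upsilon(G_{kk})\le M_0$ whenever $\gamma_z^{(k)}\ge1/8$ and $n\eta$ is large. If in addition the hypotheses of Lemma \ref{lweak} hold with $(z,\mu)\in\cF$, then $\E_kG_{kk}\to m_\star(z)$.
\end{corollary}

\begin{proof}
The bound follows from Lemmas \ref{lim} and \ref{lfour}. For the limit, use uniform integrability in Case I. In Case II, use dominated convergence in $\E_kG_{kk}=i\int_0^\infty\E_ke^{isw}ds$.
\end{proof}

\subsection{Concentration}

The next lemma is a variant of Chatterjee's method of exchangeable pairs \cite{Ch}. A \emph{cutoff} is a function $\chi(A)\in[0,1]$ that varies by at most $\Delta/(n\eta)$ when one row and the corresponding column are changed. By \eqref{rank}, Lipschitz functions of $\gamma_z$, $\hn_z(\Upsilon)$ and $d(\hn_z,\mu)$ provide cutoffs with $\Delta=O(1)$.

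\begin{lemma}\label{lconc}
Let $\chi$ be a cutoff and $f$ a real $\ell$-Lipschitz function with $|\hn_z(f)|\le\Delta'$ on $\{\chi>0\}$. Assume that, for each $k$,
\[
\E_kf(G_{kk})\le0\quad\text{and}\quad\E_k|f(G_{kk})|\le\kappa
\]
whenever $\chi>0$ for some value of row $k$. If $0<t\le\kappa$ and $n\eta\ge2\kappa\Delta/t$, then
\[
\P(\chi=1,\ \hn_z(f)\ge t)\le\exp\Big(-\frac{t^2n\eta}{16\kappa(\Delta\Delta'+2\ell)}\Big).
\]
\end{lemma}

\begin{proof}
Let $Y_k=\chi f(G_{kk})$ and $W=\frac1n\sum_kY_k$. Then $\E_k|Y_k|\le\kappa$ and $\E_kY_k\le\kappa\Delta/(n\eta)\le t/2$. By \eqref{rank}, $W$ varies by at most $\delta=(\Delta\Delta'+2\ell)/(n\eta)$ when one row is changed. For $0\le\theta\le1/\delta$, it follows that $|e^{\theta W}-\E_ke^{\theta W}|\le2\theta\delta\,\E_ke^{\theta W}$. Hence
\[
\frac d{d\theta}\E e^{\theta W}=\frac1n\sum_k\E\big[Y_ke^{\theta W}\big]\le(t/2+2\kappa\delta\theta)\,\E e^{\theta W}.
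\]
Integrate, and use Markov's inequality with $\theta=t/(4\kappa\delta)$.
\end{proof}

\subsection{Proof of Proposition \ref{pll}}

Set $M=M_0+3$.

\paragraph{Step 1: the moment improves.} Choose a cutoff equal to $1$ on $\{\gamma_z\ge\frac14,\ \hn_z(\Upsilon)\le2M\}$ and supported in $\{\gamma_z\ge\frac3{16},\ \hn_z(\Upsilon)\le3M\}$. If it is positive for some value of row $k$, then $\gamma_z^{(k)}\ge1/8$ by \eqref{rank}. Corollary \ref{crow} and Lemma \ref{lconc} with $f=\Upsilon-M_0$ give
\begin{equation}\label{s1}
\P\big(\gamma_z\ge\tfrac14,\ M<\hn_z(\Upsilon)\le2M\big)\le Ce^{-cn\eta}.
\end{equation}

\paragraph{Step 2: only fixed points are likely.} Let $\cK$ be the set of pairs $(z,\mu)$ such that $z\in\cS$, $\mu(\Upsilon)\le M$, $\dist((z,\mu),\cF)\ge\eps$, and either $\mu(\psi)\ge1/4$ or $\Im z=1$. It is compact and does not contain $(0,\delta_0)$. By \eqref{gap} and uniqueness in $\C_+$, it contains no fixed point.

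Given $(z_0,\mu_0)\in\cK$, pick a bounded Lipschitz $f$ with $\Phi_{z_0}(\mu_0)(f)<0<\mu_0(f)$. Lemma \ref{lweak} and an argument by contradiction provide $\delta>0$ with the following property. If $|z-z_0|$, $d(\hn_z^{(k)},\mu_0)$ and $1/(n\eta)$ are at most $\delta$, and $\hn_z^{(k)}(\Upsilon)\le3M$, then $\E_kf(G_{kk})\le0$. Apply Lemma \ref{lconc} with a cutoff in $d(\hn_z,\mu_0)$ and $\hn_z(\Upsilon)$. It shows that $(z,\hn_z)$ belongs to a fixed small neighbourhood of $(z_0,\mu_0)$ in $\cK$ with probability at most $Ce^{-cn\eta}$. Finitely many such neighbourhoods cover $\cK$, so
\begin{equation}\label{s2}
\P\big((z,\hn_z)\in\cK\big)\le Ce^{-cn\eta}.
\end{equation}

\paragraph{Step 3: continuity in $\eta$.} We may take $\eps$ so small that $\dist((z,\mu),\cF)\le\eps$ implies $\mu(\psi)\ge3/8$. Let $z_j=E+i\eta_j$ with $\eta_j=\max((1+\varrho)^{-j},\eta)$, stopping when $\eta_j=\eta$. Let $\mathcal E_j$ be the event that $\hn_{z_j}(\Upsilon)\le M$ and $\dist((z_j,\hn_{z_j}),\cF)\le\eps$. At $\eta_0=1$ we always have $\hn_{z_0}(\Upsilon)\le3$, so $\P(\mathcal E_0^c)\le Ce^{-cn}$ by \eqref{s2}.

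On $\mathcal E_j$, \eqref{mono} shows that the diagonal entries move by at most $\varrho M$ on average between $z_j$ and any point of $[z_j,z_{j+1}]$. So, for a small constant $\varrho$, the event $\mathcal E_0\cap\dots\cap\mathcal E_j$ implies $\gamma_{z_{j+1}}\ge1/4$ and $\hn_{z_{j+1}}(\Upsilon)\le2M$. By \eqref{s1} and \eqref{s2},
\[
\P(\mathcal E_0\cap\dots\cap\mathcal E_j\cap\mathcal E_{j+1}^c)\le Ce^{-cn\eta_{j+1}}.
\]
These bounds sum to at most $Ce^{-cn\eta}$. This proves the first three assertions.

\paragraph{Step 4: the trace.} By Corollary \ref{crow} and compactness, there is $\delta>0$ such that
\[
|\E_kG_{kk}-m_\star(z)|\le\eps/2
\]
whenever $\gamma^{(k)}_z\ge1/8$, $\hn_z^{(k)}(\Upsilon)\le3M$, $\dist((z,\hn_z^{(k)}),\cF)\le\delta$ and $n\eta\ge1/\delta$. Apply Step 3 with $\delta/4$ in place of $\eps$. Then apply Lemma \ref{lconc} to $f(r)=\pm(\Im r-\Im m_\star(z))-\eps/2$, with a cutoff in these three quantities.\qed

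\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{thll}]
By subdivision, it suffices to treat $I=[E-\eta,E+\eta]$ with $\eta$ small. By density in $\mathcal W$, there are finite real combinations $g_\pm$ of the $p_\zeta$ with $g_-\le\ind_{(-1,1)}\le\ind_{[-1,1]}\le g_+$ and $\int(g_+-g_-)$ arbitrarily small. Now
\[
\frac1{n\eta}\sum_ip_\zeta\Big(\frac{\lambda_i-E}\eta\Big)=\frac1n\Im\Tr G(E+\eta\zeta),\qquad\Im m_\star(E+\eta\zeta)\xrightarrow[\eta\to0]{}f_\star(E)\int p_\zeta,
\]
uniformly in $E\in K$. Apply Proposition \ref{pll}, on a neighbourhood of $K$, at these finitely many points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thdel}(i)]
Let $I=[E-\eta,E+\eta]$. By Theorem \ref{thll}, $|\Lambda_I|\ge cn\eta$ except with probability $Ce^{-cn\eta}$. By \eqref{PI}, it remains to bound $\frac1n\sum_k(\Im G_{kk})^2$ on the event $\{\gamma_z\ge1/4\}$.

Let $T=(n\eta)^{1/4}$. When $\gamma_z^{(k)}\ge1/8$, \eqref{lap} gives $\E_k|G_{kk}|^2\le C_1$. Apply Lemma \ref{lconc} to $f(r)=(\Im r\wedge T)^2-C_1$, with a cutoff in $\gamma_z$. It bounds the truncated average by $C_1+1$, except with probability $Ce^{-c\sqrt{n\eta}}$. By \eqref{lap} and Markov's inequality, the terms with $\Im G_{kk}>T$ contribute at most $1$, except with probability $Ce^{-cT^{\beta/2}}$.
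\end{proof}

\begin{proof}[Proof of Theorem \ref{thdel}(ii)]
Let $L$ be large and $L\log n/n\le\eta\le1$. Use the first bound of \eqref{lap} with $s=(L\log n)^{1/\beta}$. On $\{\gamma_z^{(k)}\ge1/8\}$, Markov's inequality gives $\P_k(x^T(\Im H)x\le(\log n)/s)\le2n^{1-cL}$. Since $|G_{kk}|\le1/x^T(\Im H)x$, Proposition \ref{pll} yields
\begin{equation}\label{maxG}
\P\Big(\max_k|G_{kk}(z)|>L^{1/\beta}(\log n)^{1/\beta-1}\Big)\le Cn^{2-cL}.
\end{equation}
Take $\eta=L\log n/n$, cover $K$ by $O(n)$ intervals $[E-\eta,E+\eta]$ with $E\in K$, and use \eqref{PI}. This gives $u_i(k)^2\le C(\log n)^{1/\beta}/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thloc}(i)]
Here $\cF$ is the graph of $z\mapsto\nu_z$, and $\nu_E$ is real for $E\in K$. Let $\delta>0$ and $I=[E-\eta,E+\eta]$ with $\eta$ small. By Proposition \ref{pll} and Theorem \ref{thll}, except with probability $Ce^{-cn\eta}$ we have $\frac1n\sum_k(\Im G_{kk})^\beta\le\delta$ and $|\Lambda_I|\ge n\eta\min_Kf_\star$. The numbers $nP_I(k)$ have mean $1$. As in \cite[Section 2]{BG17}, H\"older's inequality and \eqref{PI} give
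\[
Q_I^{-(1-\beta)}\le\frac1n\sum_k(nP_I(k))^\beta\le C_K\delta.\qedhere
\]
\end{proof}

\section{GOE statistics: proof of Theorem \ref{thdel}(iii)}\label{secgoe}

We follow the three-step strategy \cite{EY}. As in \cite{ALY}, the Gaussian component is taken out of the small entries. Because our local law holds at all scales, this component can be very small. Set
\[
\delta=1/100,\qquad t=n^{-1+\delta},\qquad\sigma^2=t/n,\qquad\tau=n^{-3\delta}.
\]
Define $\theta\in(0,1)$ by $(2\theta-\theta^2)\E[A_{12}^2;|A_{12}|\le\tau]=\sigma^2$, so that $\theta\to0$. Let $V_{ii}=A_{ii}$ and $V_{ij}=A_{ij}(1-\theta\ind\{|A_{ij}|\le\tau\})$ for $i\ne j$. Let $W$ be an independent GOE matrix with off-diagonal variance $1/n$.

Consider the matrices in which each entry is taken from $A$, from $V$ or from $V+\sqrt tW$. They satisfy \eqref{H} uniformly, because $\theta\to0$, $\sigma\le n^{-3/4}$ and $n\sigma^{2p}\to0$. The estimates of Case I hold uniformly over them, as one sees by selecting the worst matrix for each $n$.

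\paragraph{Step 1: the matrix $V+\sqrt tW$.} We use \cite[Theorem 2.2]{LSY} in the following form. Let $V$ be deterministic, with Stieltjes transform $m_V$. Assume that $\|V\|\le n^C$, and that $c\le\Im m_V(E'+i\eta)\le C$ for $|E'-E|\le n^{-\delta}$ and $n^{-1+\delta/2}\le\eta\le10$. Let $m_t(z)\in\C_+$ be the unique solution of $m_t=m_V(z+tm_t)$, and let $\pi\rho_t=\lim_{\eta\to0}\Im m_t(E+i\eta)$. Then, for each smooth compactly supported test function, the $k$-point statistics of $V+\sqrt tW$ at $E$, rescaled by $n\rho_t$, differ from those of the GOE by $O(n^{-c})$.

By Proposition \ref{pll} and a net argument, $\Im m_V=\Im m_\star+o(1)$ uniformly in this region for $\eta\le1$, with overwhelming probability. The range $1\le\eta\le10$ follows from \eqref{mono}. The norm bound holds with probability $1-n^{-k-1}$ if $C$ is large, which suffices since the statistic is $O(n^k)$.

We next use the elementary bound
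\begin{equation}\label{dyadic}
\frac1{|u-i\eta|}\le C+C\sum_{j\ge0:\,2^j\eta\le1}\frac{2^j\eta}{u^2+4^j\eta^2},\qquad u\in\R,\ 0<\eta\le1 .
\end{equation}
It gives $|m_V|\le C\log n$ in the same region. For small fixed $\eps$ and $0<\eta\le t$, the map $m\mapsto m_V(E+i\eta+tm)$ therefore preserves the rectangle $\{|\Re m|\le\log^2n,\ |\Im m-\pi f_\star(E)|\le\eps\}$. By Brouwer's theorem, $m_t(E+i\eta)$ lies in this rectangle. Hence $\rho_t\to f_\star(E)$, and the conclusion of Theorem \ref{thdel}(iii) holds for $V+\sqrt tW$.

\paragraph{Step 2: derivative bounds.} Let $F(A)=\prod_{l\le k}\Tr\phi_l(n(A-E))$ with $\phi_l\in C_c^\infty(\R)$. It suffices to prove that
\begin{equation}\label{comp}
\E F(A)-\E F(V+\sqrt tW)\to0
\end{equation}
for all such $F$. Indeed, for a smooth tensor product $O$, the sum over distinct indices is a linear combination of such products. A general $O$ is a uniform limit of combinations of tensor products with a common compact support.

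Set
\[
\Xi=1+\max_j\sum_i\frac{u_i(j)^2}{|\lambda_i-E-i/n|}\le n+1 .
\]
By \eqref{maxG}, \eqref{mono} and \eqref{dyadic}, for every $\eps>0$ we have $\Xi\le n^\eps$ with overwhelming probability, for each of our matrices. All entries of $G(E+i\eta)$, $\eta\ge1/n$, are bounded by $\Xi$. If one matrix entry and its transpose are changed by at most $1/(4\Xi)$, the resolvent identity bounds the new entries by $2\Xi$. By \eqref{dyadic}, the new value of $\Xi$ is then at most $C\Xi\log n$.

For bounded $\zeta$, the entries of $G(E+\zeta/n)$ are $O(\Xi/|\Im\zeta|)$, and those of $n^{-1}G(E+\zeta/n)^2$ are $O(\Xi/|\Im\zeta|^2)$. The Helffer--Sj\"ostrand formula reads
\[
\Tr\phi(n(A-E))=\frac1\pi\int\bar\partial\tilde\phi(\zeta)\,\frac1n\Tr G(E+\zeta/n)\,d^2\zeta,
\]
where the extension $\tilde\phi$ is compactly supported and $\bar\partial\tilde\phi=O(|\Im\zeta|^5)$. So $F$ and its first three derivatives in any matrix entry are $O(\Xi^{k+3})$.

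\paragraph{Step 3: replacement.} We replace the entries one at a time. Fix $i<j$ and regard $F$ as a function of the $(i,j)$ entry. Write $a=A_{ij}$ and $v=V_{ij}$, and let $g$ be standard Gaussian. By Step 2, with overwhelming probability the first three derivatives are at most $n^\delta$ on $[v-3\tau,v+3\tau]$. They are always polynomially bounded. If $|a|\le\tau$, this interval contains $0$ and $a$; otherwise $v=a$.

Recall that $a$ is symmetric, that $\E(a^2-v^2)=\sigma^2$, and that $\sigma$ and $\P(|a|>\tau)$ are $O(\tau)$. Taylor's formula gives
\begin{align*}
\E F(a)-\E F(v)&=\tfrac12\sigma^2\E F''(0)+O(n^\delta\sigma^2\tau),\\
\E F(v+\sigma g)-\E F(v)&=\tfrac12\sigma^2\E F''(v)+O(n^\delta\sigma^3)=\tfrac12\sigma^2\E F''(0)+O(n^\delta\sigma^2\tau).
\end{align*}
The total error over the off-diagonal entries is $O(n^{2+\delta}\sigma^2\tau)=O(n^{-\delta})$. Each diagonal entry contributes $O(n^\delta\sigma^2)$. This proves \eqref{comp}.\qed

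\section{Poisson statistics: proof of Theorem \ref{thloc}(ii)--(iii)}\label{secpoi}

In this section the entries are stable, $\alpha<1$ and $|E|>E_\alpha$, so that $\lambda_\star=\lambda_\star(E)<1$. We fix $\eta=(\log n)^2/n$ and $z_0=E+i\eta$. Resolvents are evaluated at $z_0$ unless stated otherwise.

Let $M$ be given by Proposition \ref{pll} in Case II with $K=\{E\}$. Call a minor \emph{$\eps$-good} if the empirical measure $\hn$ of the diagonal of its padded resolvent satisfies $\hn(\Upsilon)\le2M$ and $d(\hn,\nu_E)\le\eps$. By Proposition \ref{pll} and \eqref{rank}, for fixed $\eps$ all minors obtained by deleting $O(\log n)$ rows are $\eps$-good with overwhelming probability. For small $\eps$, Lemma \ref{lfour} applies to them.

\subsection{Fractional moments}

We use the fractional moment method of \cite{AM}, with a weight analogous to the one used on the limiting tree in \cite{ABL}. With $\tau$ as in \eqref{defF}, set
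\[
F_q(r)=|r|^{(\alpha-q)/2}e^{\tau\arg r},\qquad\check F_q(w)=|w|^{-q}F_q(-1/w).
\]

\begin{lemma}\label{lcontr}
Let $\lambda'=(1+\lambda_\star)/2$. There are $\eps>0$ and $q_0\in(\max(\alpha,\frac12),1)$ such that the following holds for large $n$. For every $\eps$-good minor with resolvent $H$, every index $j$ of this minor, and every $q\in[q_0,1]$,
\[
n\,\E_k\big[|x_j|^q\check F_q(w)\big]\le\lambda'F_q(H_{jj}).
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $n\to\infty$, $\eps\to0$, $q\to1$ and $\theta:=\arg H_{jj}\to\theta_0$. The density of $x_j$ is at most $Cn^{-1}|x|^{-1-\alpha}$, and it is equivalent to $\beta n^{-1}|x|^{-1-\alpha}$ when $n^{1/\alpha}|x|\to\infty$. Substitute $x_j=y|H_{jj}|^{-1/2}$ and recall that $|H_{jj}|\le n$. The left side becomes $|H_{jj}|^{(\alpha-q)/2}\E_k\mathcal I$, where
\[
\mathcal I=\int_\R\omega_n(y)|y|^{q-1-\alpha}\check F_q(e^{i\theta}y^2+2Ly+w_j)\,dy,\qquad L=|H_{jj}|^{-1/2}\sum_{l\ne j}H_{jl}x_l .
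\]
Here $\omega_n$ is bounded and tends to $\beta$ pointwise, and $w_j$ is the value of $w$ at $x_j=0$.

The Ward identity gives $\sum_l|H_{jl}|^2/|H_{jj}|\le1/\eta$. By truncation as in Lemma \ref{lweak}, $L\to0$ in probability. It follows that $w-w_j\to0$ in probability, so $w_j\to Z_E$ in distribution. Let $y_1,y_2$ be the roots of the quadratic polynomial in $\mathcal I$. In the limit they are distinct and nonzero, and the singularities at $0,y_1,y_2$ have exponents below $1$. Hence $\mathcal I$ converges in distribution to $\int\sL(d\xi)\sqrt\xi\,\check F(Z_E+\xi e^{i\theta_0})$.

To obtain uniform integrability, we claim that
\[
\mathcal I\le C\int_\R|y|^{q-1-\alpha}|(y-y_1)(y-y_2)|^{-(\alpha+q)/2}dy\le C\big(|y_1y_2|^{-\alpha}+|y_1-y_2|^{-2\alpha}\big).
\]
The last two expressions are homogeneous of degree $-2\alpha$ in $(y_1,y_2)$, so we may assume $|y_1|\le|y_2|=1$. If $|y_1|\le1/2$, only the singularities at $0$ and $y_1$ can merge. Their exponents sum to less than $1+\alpha$, which gives $O(|y_1|^{-\alpha})$. If $|y_1|>1/2$, only those at $y_1$ and $y_2$ can merge. Their exponents sum to less than $1+2\alpha$, which gives $O(|y_1-y_2|^{-2\alpha})$. This proves the claim.

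Now $|y_1y_2|=|w_j|$. By \eqref{schur}, $|y_1-y_2|^2=4|z_0-A_{kk}+x^TH^{(j)}x|$, where $H^{(j)}$ is the resolvent with $j$ also removed. By Lemma \ref{lfour}, both variables have bounded negative moments of order $(1+\alpha)/2>\alpha$. So $\mathcal I$ is uniformly integrable, and $\E_k\mathcal I\to T(e^{i\theta_0})\le\lambda_\star e^{\tau\theta_0}$ by \eqref{TF}. This is a contradiction.
\end{proof}

\begin{lemma}\label{lfm}
Let $H=G^{(1)}$, $a_j=\|He_j\|$ and $b_j=\eta\|H^2e_j\|$. There is $\gamma>0$ such that $\E a_j^\alpha\le C$ and $\E(n^\gamma b_j)^\alpha\le Cn^{-\gamma}$.
\end{lemma}

\begin{proof}
Let $R$ be the resolvent of $A$ with the first $m$ rows and columns removed, and let $k=m+1$. Let $R'$ be the resolvent with $k$ also removed. Put $r=R_{kk}$, $a=\|Re_k\|$ and $b=\eta\|R^2e_k\|$, and define $a'_j,b_j'$ from $R'$ in the same way. We have $b\le a$ and $\eta a^2=\Im r$. From $Re_k=r(e_k-R'x)$ and its derivative in $z$,
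\[
a\le|r|\Big(1+\sum_j|x_j|a_j'\Big),\qquad b\le\frac{\Im r}{|r|}\,a+|r|\sum_j|x_j|b_j' .
\]
Let $q=q_0$, $N_m=\E[aF_1(r)]$ and $N_m'=\E[b^qF_q(r)]$. Both integrands are at most $C|r|^\beta\eta^{-1/2}\le Cn$, so minors that are not good contribute $O(n^{-D})$. For $m=O(\log n)$, Lemmas \ref{lfour} and \ref{lcontr} and exchangeability give $N_m\le C+\lambda'N_{m+1}$. Iterating $C\log n$ times, we get $N_m\le C$ for $m=O(\log n)$.

Since $q\ge(1-q)/2$,
\[
\Big(\frac{\Im r}{|r|}\Big)^qa^qF_q(r)\le\Big(\frac{\eta a^2}{|r|}\Big)^{(1-q)/2}a^qF_q(r)=\eta^{(1-q)/2}aF_1(r).
\]
By subadditivity of $u\mapsto u^q$, we obtain in the same way $N_m'\le C\eta^{(1-q)/2}+\lambda'N'_{m+1}$. Hence $N_1'\le C\eta^{(1-q)/2}$.

Finally, $F_1(r)^{-\alpha/(1-\alpha)}$ and $F_q(r)^{-\alpha/(q-\alpha)}$ are $O(|r|^\beta)$, which has bounded expectation. H\"older's inequality gives $\E a_j^\alpha\le CN_1^\alpha$ and $\E b_j^\alpha\le C(N_1')^{\alpha/q}$.
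\end{proof}

\subsection{The microscopic scale}

From now on $k=1$, $H=G^{(1)}(z_0)$, and $z=E+\zeta/n$ with $\zeta$ in a compact subset of $\C_+$. For real $u$ we have $|u-z_0|\le C(\log n)^2|u-z|$. Hence, for real vectors $v,v'$,
\begin{equation}\label{micro}
|v^T(G^{(1)}(z)-H)v'|\le C\eta(\log n)^2\|Hv\|\|Hv'\|,\qquad\Im G_{11}(z)\le C(\log n)^2\Im G_{11}(z_0).
\end{equation}
We also use that, for $c_j\ge0$ and $\alpha<1$,
\begin{equation}\label{union}
\ind\Big\{\sum_j|x_j|c_j>1\Big\}\le\sum_j\min(1,|x_j|c_j),\qquad\E\min(1,|x_j|c_j)\le Cc_j^\alpha/n .
\end{equation}
Choose $\eps_n\to0$ so slowly that the minor is $\eps_n$-good with probability at least $1-n^{-2}$. Let $\cM$ be the event that it is $\eps_n$-good and that $\frac1n\sum_ja_j^\alpha\le n^{\alpha/8}$. Let $\cG=\{\eta\|H^2x\|\le n^{-\gamma}\}$. By Lemma \ref{lfm} and \eqref{union}, $\P(\cM^c)$ and $\P(\cG^c)$ are $O(n^{-c})$.

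\paragraph{Step 1: conditional density.} On $\cM$, all but $o(n)$ indices have $a_j\le n^{1/4}$. By \eqref{pairs} and \eqref{micro}, $G^{(1)}(z)$ is then $(a/2)$-regular, with $a$ the constant of Section \ref{secll}. By \eqref{union}, $\|Hx\|\le n^{1/4}$ with conditional probability $1-o(1)$. So $w(z)-w(z_0)\to0$ in probability, and $w(z)\to Z_E$ in distribution by Lemma \ref{lweak}. Lemma \ref{lfour} and dominated convergence give, uniformly on $\cM$,
\begin{equation}\label{wegner}
\E_1\Im G_{11}(z)=\pi f_\star(E)+o(1),\qquad\E_1[\Im G_{11}(z)\mid x_j]\le C .
\end{equation}
On a good minor, the second bound also holds at $z_0$. With \eqref{micro}, \eqref{union} and Lemma \ref{lfm}, this gives
\begin{equation}\label{negl}
\E[\Im G_{11}(z);\cM^c\cup\cG^c]\le C(\log n)^2\Big(\P(\cM^c)+\frac1n\sum_j\E(n^\gamma b_j)^\alpha\Big)+O(1/n)\to0 .
\end{equation}

\paragraph{Step 2: one row adds one eigenvalue.} Let $w_*=1+\|Hx\|^2=\Im w(z_0)/\eta$. Define the real number $t_*$ by $w(z_0)=w_*(z_0-E-t_*/n)$. The resolvent identity gives
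\[
w(z)-\frac{w_*}n(\zeta-t_*)=(z-z_0)(z-\bar z_0)\,x^TG^{(1)}(z)H\bar Hx .
\]
The right side is at most $C\eta^2(\log n)^2\|Hx\|\|H^2x\|$ in modulus. On $\cG$ this is $o(w_*/n)$, locally uniformly in $\zeta$. By Cauchy's formula, $w'(z)=(1+o(1))w_*$.

Let $N$ and $N'$ be the point processes of the eigenvalues of $A$ and of its minor, centred at $E$ and multiplied by $n$. Since $\Tr G-\Tr G^{(1)}=-w'/w$, we obtain on $\cG$
\begin{equation}\label{one}
\Im G_{11}(z)=(1+o(1))\frac n{w_*}p_\zeta(t_*),\qquad N(p_\zeta)=N'(p_\zeta)+p_\zeta(t_*)+o(1).
\end{equation}
Moreover $|t_*|\to\infty$ in probability. Indeed $w(z)\to Z_E$, which has no atom at $0$, while $w_*\le1+\sqrt n$ with probability tending to one.

\subsection{Proof of Theorem \ref{thloc}(ii)}

Let $\phi$ be a finite combination of the $p_\zeta$ with nonnegative coefficients. For $\theta\ge0$ let $\ell_n(\theta)=\E e^{-\theta N(\phi)}$. By Step 2, $\E e^{-\theta N'(\phi)}=\ell_n(\theta)+o(1)$. Define a measure on $\R$ by
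\[
\varpi_n=\E\Big[e^{-\theta N'(\phi)}\,\ind_\cG\,\frac n{w_*}\,\delta_{t_*}\Big].
\]
The process $N'$ depends only on the minor. So \eqref{wegner}, \eqref{negl} and \eqref{one} give $\varpi_n(p_\zeta)=\pi f_\star(E)\ell_n(\theta)+o(1)$ for every $\zeta\in\C_+$. Taking $\zeta=i$ shows that the $\varpi_n$ are bounded on $\mathcal W$. By density,
\begin{equation}\label{varpi}
\varpi_n(g)=f_\star(E)\,\ell_n(\theta)\int g+o(1),\qquad g\in\mathcal W .
\end{equation}
By exchangeability, $\E[N(p_\zeta)e^{-\theta N(\phi)}]=\E[\Im G_{11}(z)e^{-\theta N(\phi)}]$. Using \eqref{negl} and \eqref{one} once more,
\[
-\ell_n'(\theta)=\varpi_n(\phi e^{-\theta\phi})+o(1)=f_\star(E)\,\ell_n(\theta)\int\phi e^{-\theta\phi}+o(1).
\]
The errors are bounded in $n$ and $\theta$, because $\E N(\phi)\le C$. Integrating in $\theta$, we find
\[
\ell_n(1)\to\exp\Big(-f_\star(E)\int(1-e^{-\phi})\Big),
\]
which is the Laplace functional of the Poisson process. So the variables $N(p_\zeta)$ converge jointly in distribution. Since $\E N(p_i)\le C$, density in $\mathcal W$ extends the convergence to $N(g)$ for all $g\in C_c(\R)$.\qed

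\subsection{Proof of Theorem \ref{thloc}(iii)}

By exchangeability, the quantity to be bounded is $\E U$, where
\[
U=n\sum_{i:|\lambda_i-E|\le L/n}u_i(1)^2\,\ind\{u_i(1)^2\le\eps\}.
\]
Take $\zeta=i$. Then $U\le C\Im G_{11}(z)$, so by \eqref{negl} we may restrict to $\cM\cap\cG$. Let $T\ge2$.

The event $\{w_*>T\}$ implies $\sum_j|x_j|a_j>\sqrt{T-1}$. By \eqref{union}, \eqref{wegner} and Lemma \ref{lfm}, it contributes at most $CT^{-\beta}$. By \eqref{one} and \eqref{varpi} with $\theta=0$, the event $\{|t_*|>T\}$ contributes at most $C/T+o(1)$.

On the remaining event, \eqref{one} gives $\Im G_{11}(z)\ge cn/T^3$. By interlacing,
\[
U\le n\eps\big(N'([-L,L])+1\big)\le C\eps T^3\big(N'([-L,L])+1\big)\Im G_{11}(z).
\]
Since $\E N'([-L,L])\le1+C\E N(p_i)\le C$, \eqref{wegner} bounds this contribution by $C\eps T^3$. We let $n\to\infty$, then $\eps\to0$, and finally $T\to\infty$.\qed

\end{document}
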